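\documentclass{amsproc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Res}{Res}
\newcommand{\FF}{{\mathbf{F}}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calO}{{\mathcal O}}

\begin{document}

\title[Weil's bound over nonsquare fields]
{Lowering the constant in Weil's bound over finite fields of nonsquare order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $\varepsilon>0$ there is a $\delta>0$ with the
following property: If $q$ is a large prime power that is not a square,
then every curve over $\FF_q$ of genus $g\ge q^{1/2+\varepsilon}$ has at
most $(2-\delta)g\sqrt q$ rational points. The exponent $1/2$ cannot be
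lowered, and the statement is false for square~$q$.
\end{abstract}

\maketitle

\section{Introduction}
\label{S:intro}

We write $N_q(g)$ for the largest number of rational points that a
smooth, projective, geometrically connected curve of genus $g$ over
$\FF_q$ can have. Weil's theorem says that
\begin{equation}
\label{EQ:weil}
N_q(g)\le q+1+2g\sqrt q.
\end{equation}
In this paper we show that when $q$ is not a square, this bound is too
large by a constant factor almost as soon as the term $2g\sqrt q$
overtakes the term $q+1$.

For curves of large genus such an improvement is classical.
Ihara~\cite{Ihara} proved an inequality that implies
\begin{equation}
\label{EQ:ihara}
N_q(g)\le q+1+g\sqrt{2q}+q\sqrt g,
\end{equation}
so the constant $2$ in \eqref{EQ:weil} may be replaced with $\sqrt2+o(1)$
when $g/q\to\infty$. Oesterl\'e's bounds (see~\cite{Serre}
and~\cite{HalPer}) continue this pattern, and lead in the limit to the
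bound of Drinfeld and Vl\u adu\c t~\cite{DV}. None of these results
improves on \eqref{EQ:weil} when $g\le(q-\sqrt q)/2$.

Much less is known below that threshold. Serre~\cite{Serre} replaced
$2\sqrt q$ with $\lfloor2\sqrt q\rfloor$, which saves fewer than $g$
points. The methods of Howe and Lauter~\cite{HL}, which
Howe~\cite{Howe} used to determine many values of $N_q(4)$, eliminate
point counts that lie close to the known upper bounds. Larger savings are
available for special curves, such as hyperelliptic curves over prime
fields~\cite{Stark}, Artin--Schreier curves~\cite{CX,RW}, and curves with
a suitable linear system of small degree~\cite{SV}. But we know of no
published result for arbitrary curves that lowers the constant $2$ in
this range. Any such result has to distinguish between fields, because
over fields of square order the bound \eqref{EQ:weil} is attained at all
scales from $g\approx\sqrt q$ to $g\approx q/2$.

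Our main theorem lowers the constant over all of the other fields.

\begin{theorem}
\label{T:main}
For every $\varepsilon>0$ there are effectively computable constants
$\delta>0$ and $C>0$ such that
\[
N_q(g)\le\max\bigl\{(2-\delta)\,g\sqrt q,\ C q^{1+\varepsilon}\bigr\}
\]
for every nonsquare prime power $q$ and every $g\ge0$.
\end{theorem}

The constants do not depend on the characteristic, so the theorem applies
to prime fields and to the fields $\FF_{2^n}$ with $n$ odd alike. It
locates the scale at which Weil's bound stops being asymptotically
correct. Suppose $q\to\infty$ through nonsquares and
$\log g/\log q\to\alpha$. If $\alpha<1/2$, then the ratio of the two sides
of \eqref{EQ:weil} tends to $1$, by Weil's lower bound. If $\alpha>1/2$,
then the ratio stays bounded away from $1$, by Theorem~\ref{T:main}.

The value of $\delta$ that we obtain is very small. In large
characteristic the same argument gives more substantial constants.

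\begin{theorem}
\label{T:large}
Let $q$ be an odd power of a prime $p$, let $g\ge1$ and $k\ge2$ be
integers, and set
\[
\eta=\frac{12k}{\sqrt p}+\frac{32k\sqrt q}{g^{1-1/k}}.
\]
If $\eta<2^{2-k}$, then
\[
N_q(g)\le\frac{2g\sqrt q}{\sqrt{1+2^{2-k}-\eta}}.
\]
\end{theorem}

The case $k=2$ recovers Ihara's constant $\sqrt2$. Thus Ihara's bound is
the first in an infinite sequence of bounds whose thresholds decrease
from $q$ toward $\sqrt q$. Table~\ref{Tab:constants} lists the first few.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.25}
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
$k$ & $\gamma=k/(2k-2)$ & Weil--Ihara & Theorem~\ref{T:large}\\
\hline
$2$ & $1$   & $1.415$ & $1.415$\\
$3$ & $3/4$ & $2$     & $1.633$\\
$4$ & $2/3$ & $2$     & $1.789$\\
$5$ & $5/8$ & $2$     & $1.886$\\
$6$ & $3/5$ & $2$     & $1.941$\\
\hline
\end{tabular}
\end{center}
\vskip0.5em
\caption{Upper bounds on $\limsup N_q(g)/(g\sqrt q)$, for odd powers $q$
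of $p$, as $p\to\infty$ and $g/q^\gamma\to\infty$.}
\label{Tab:constants}
\end{table}

These results are asymptotic in $q$. They do not improve the tables of
$N_q(g)$ for small fields, they say nothing new for fixed $g$, and they do
not improve the Drinfeld--Vl\u adu\c t bound. We also leave open whether a
single $\delta$ works whenever $g/\sqrt q\to\infty$.

Our proof belongs to the tradition of Stepanov~\cite{Stepanov} and
Bombieri~\cite{Bombieri}, in which rational points are counted as zeros
of an auxiliary function. We borrow two further ideas from Diophantine
approximation. As in Roth's theorem~\cite{Roth}, we reach the optimal
exponent by letting the number of variables grow. As in proofs of Dyson's
lemma~\cite{Dyson,Vojta}, we limit the singularities of a polynomial by
playing it against its own derivatives.

In Section~\ref{S:restrictions} we attach a real number, the
\emph{excess}, to every homogeneous polynomial in $k$ variables, and we
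deduce both theorems from two propositions. The first says that a curve
with many points gives rise to a polynomial of small excess; we prove it
in Section~\ref{S:cones}. The second says that the excess cannot be
small. Its proof is an induction on $k$, for which we develop the tools
in Section~\ref{S:elimination} and which we carry out in
Section~\ref{S:excess}. The examples in Section~\ref{S:examples} show
which features of Theorem~\ref{T:main} cannot be improved.

\section{Restrictions on curves with many points}
\label{S:restrictions}

Throughout the paper $\kappa$ is an algebraic closure of $\FF_p$, and
$\lambda\ge1$ is a real parameter. In the applications $\lambda$ will be a
little larger than $\sqrt q$. A \emph{form} is a nonzero homogeneous
polynomial with coefficients in $\kappa$.

Let $k\ge2$. We define $k+1$ weighted degrees on the nonzero elements $F$
of $\kappa[t_1,\dots,t_k]$. In each case the weighted degree of $F$ is the
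largest weight of a monomial that occurs in it.
\begin{itemize}
\item Choose an index $b$, and write $F$ in terms of $t_b$ and the
differences $t_c-t_b$ with $c\ne b$. Give $t_b$ weight $1$ and the
differences weight $0$. We call the resulting degree $e(F)$.
\item Given an index $a$, choose $b\ne a$, and write $F$ in terms of
$t_a$, $t_b$, and the differences $t_c-t_b$ with $c\ne a,b$. Give $t_a$
weight $-\lambda$, give $t_b$ weight $1$, and give the differences weight
$0$. We call the resulting degree $d_a(F)$.
\end{itemize}
Changing $b$ adds a difference to $t_b$ and transforms the differences
linearly, so these numbers do not depend on $b$. The functions $-e$ and
$-d_a$ are valuations. We define the \emph{excess} of a form $F$ to be
\[
E(F)=(\lambda+2)\,e(F)+\sum_{a=1}^k d_a(F)-\deg F.
\]
The excess is symmetric in the variables, and $E(FG)=E(F)+E(G)$.

\begin{proposition}
\label{P:global}
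Let $q$ be a power of $p$, let $k\ge2$ and $g\ge1$, and suppose that
$\lambda\le2\sqrt q$ and that
\[
\rho:=\frac{6k}{\sqrt q}+\frac{32k\sqrt q}{g^{1-1/k}}\le1.
\]
If $N_q(g)\ge2gq/\lambda$, then there is a nonconstant form $F$ in $k$
variables with
\[
E(F)\le\bigl(\lambda^2/q-1+\rho\bigr)\deg F.
\]
\end{proposition}

\begin{proposition}
\label{P:local}
Let $q$ be an odd power of $p$, and let $F$ be a form in $k\ge2$
variables. Define $\delta_2=1$ and $\delta_k=\delta_{k-1}^3/(400k^5)$ for
$k\ge3$.
\begin{enumerate}
\item If $\sqrt q\le\lambda\le2\sqrt q$, then
$E(F)\ge(2^{2-k}-6k/\sqrt p)\deg F$.
\item If $\lambda\ge2/\delta_k$ and
$|\lambda+2-\sqrt q|\le\delta_k(\lambda+2)$, then $E(F)\ge\delta_k\deg F$.
\end{enumerate}
\end{proposition}

The theorems follow by comparing these two statements.

\begin{proof}[Proof of Theorem~\textup{\ref{T:main}}]
Choose $k\ge3$ with $1/(2k-2)\le\varepsilon$, and set $\delta=\delta_k/4$
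and $\lambda=(1+\delta)\sqrt q$. Suppose first that
\begin{equation}
\label{EQ:big}
\sqrt q\ge48k/\delta_k\qquad\text{and}\qquad
g^{1-1/k}\ge256k\sqrt q/\delta_k.
\end{equation}
Then the hypotheses of Proposition~\ref{P:local}(2) hold. We also have
$\rho\le\delta_k/4$ and $\lambda^2/q-1<3\delta_k/4$, so there can be no form
as in Proposition~\ref{P:global}. Therefore
\[
N_q(g)<\frac{2g\sqrt q}{1+\delta}\le(2-\delta)\,g\sqrt q.
\]

If the second inequality in \eqref{EQ:big} fails, then
$g\le(256k/\delta_k)^2q^{1/2+\varepsilon}$, and \eqref{EQ:weil} gives
$N_q(g)\le Cq^{1+\varepsilon}$ for a suitable $C$. If the first inequality
fails, then $q$ is bounded, and \eqref{EQ:ihara} gives
$N_q(g)\le(3/2)g\sqrt q$ outside an explicit finite set of pairs $(q,g)$.
We enlarge $C$ to cover these pairs.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{T:large}}]
If the bound fails, we can choose $\lambda$ with $N_q(g)\ge2gq/\lambda$ and
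$1\le\lambda^2/q<1+2^{2-k}-\eta$. We have $\rho\le\eta-6k/\sqrt p<1$, so
Proposition~\ref{P:global} produces a form with
$E(F)<(2^{2-k}-6k/\sqrt p)\deg F$. This contradicts
Proposition~\ref{P:local}(1).
\end{proof}

\section{Tangent cones on powers of a curve}
\label{S:cones}

In this section we prove Proposition~\ref{P:global}. Let $X$ be a
genus-$g$ curve over $\FF_q$ with $N\ge2gq/\lambda$ rational points. We
extend scalars to $\kappa$, and we write $\omega$ for the canonical bundle
and $\varphi\colon X\to X$ for the $q$-power Frobenius morphism. The form
$F$ will be a tangent cone of a divisor on $X^k$.

\subsection{The auxiliary section}
Let $L$ be a line bundle of degree $3g$ on $X$, and let $\calL$ be the
tensor product of its $k$ pullbacks to $X^k$. The space of sections of
$\calL$ has dimension $(2g+1)^k$. Set $M=\lfloor g^{1-1/k}\rfloor$. Since
$\rho\le1$, we have $M\ge2k$ and $M\ge g^{1-1/k}/2$.

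Let $\Delta\subset X^k$ be the small diagonal, with ideal sheaf $I$. The
sheaf $I^j/I^{j+1}$ is a sum of copies of $\omega^j$, one for each monomial
of degree $j$ in $k-1$ variables. There are at most $M^{k-1}$ such
monomials of degree less than $M$, and for $j<M$ we have
\[
h^0(X,L^k\otimes\omega^j)\le3gk+2gj<4gM.
\]
Thus vanishing to order $M$ along $\Delta$ imposes fewer than
$4gM^k\le4g^k\le(2g)^k$ linear conditions. We fix a nonzero section
$\sigma$ of $\calL$ that satisfies these conditions.

For each $P\in X(\FF_q)$ choose a uniformizer at $P$ that is defined over
$\FF_q$. Its pullbacks $t_1,\dots,t_k$ are local coordinates at
$(P,\dots,P)$, and after trivializing $\calL$ we can expand $\sigma$ as a
power series in them. Let $m$ be the smallest of the orders of these $N$
series, and let $F$ be the part of degree $m$ of a series that has order
exactly $m$. Note that $m\ge M$.

\subsection{Restriction to curves}
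For each index $a$, let $\Gamma_a\subset X^k$ be the curve of points
$(x,\dots,x,\varphi(x),x,\dots,x)$, with $\varphi(x)$ in position $a$. The
curves $\Delta$ and $\Gamma_a$ are isomorphic to $X$, and they pass through
all $N$ of the points $(P,\dots,P)$.

Let $\Gamma$ be one of these curves. It is the transversal intersection of
$k-1$ smooth divisors $D_1,\dots,D_{k-1}$. For $\Delta$ we fix an index $b$
and use the divisors $x_c=x_b$ with $c\ne b$. For $\Gamma_a$ we fix
$b\ne a$, and we use the divisor $x_a=\varphi(x_b)$ together with the
divisors $x_c=x_b$ with $c\ne a,b$. The restriction of $\calO(-D_i)$ to
$\Gamma$ is $\varphi^*\omega$ for the divisor $x_a=\varphi(x_b)$, and is
$\omega$ for the others. At $(P,\dots,P)$ the corresponding local equations
are $t_a-t_b^q$ and $t_c-t_b$.

Give each $D_i$ a positive real weight. Let $I_w$ be the sum of the ideal
sheaves $\calO(-\sum\beta_iD_i)$ over the exponent vectors $\beta$ of total
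weight at least $w$, and define $I_{>w}$ likewise. By transversality,
$I_w/I_{>w}$ is the direct sum of the line bundles
$\calO_\Gamma(-\sum\beta_iD_i)$ over the $\beta$ of weight exactly $w$. Take
$w$ to be the largest number for which $\sigma$ is a section of
$I_w\calL$. Then for some $\beta$ of weight $w$, the section $\sigma$
induces a nonzero section $\sigma_\beta$ of
$\calL(-\sum\beta_iD_i)|_\Gamma$.

Expand $\sigma$ at $(P,\dots,P)$ in powers of the local equations of the
$D_i$, with coefficients in $\kappa[[t_b]]$. The coefficient indexed by
$\beta$ is the local expansion of $\sigma_\beta$, so $\sigma_\beta$ vanishes
at $P$ to order at least $m-|\beta|$, where $|\beta|=\sum\beta_i$. Counting
zeros, and using $N\ge2gq/\lambda$, we find that
\begin{equation}
\label{EQ:zeros}
m-|\beta|\le\frac{\lambda}{2gq}\,
\deg\calL\Bigl(-\sum\beta_iD_i\Bigr)\Big|_\Gamma.
\end{equation}

First take $\Gamma=\Delta$, with all weights equal to $1$. Then
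$w=|\beta|\le m$, and the degree in \eqref{EQ:zeros} is at most $3gk+2gm$.
Every monomial of $F$ has degree at least $w$ in the differences, so
\begin{equation}
\label{EQ:ebound}
e(F)\le m-w\le(\lambda/q)(m+2k).
\end{equation}

Next take $\Gamma=\Gamma_a$. Give the divisor $x_a=\varphi(x_b)$ weight
$\lambda+1$, and give the others weight $1$. Let $i$ be the entry of $\beta$
for the first divisor and let $j$ be the sum of the other entries, so that
$w=(\lambda+1)i+j$. The degree in \eqref{EQ:zeros} is at most
$3g(q+k-1)+2g(qi+j)$, and so
\[
m-w\le(\lambda/q)(j+2q+2k).
\]
We may replace $j$ with $m$ here, because the left side is negative when
$j>m$. The linear part of $t_a-t_b^q$ is $t_a$. Therefore, if a monomial of
$F$ has degree $i'$ in $t_a$ and total degree $j'$ in the differences, then
$(\lambda+1)i'+j'\ge w$. For the weights that define $d_a$, this monomial
has weight $(m-i'-j')-\lambda i'\le m-w$. Thus
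\begin{equation}
\label{EQ:dbound}
d_a(F)\le(\lambda/q)(m+2q+2k).
\end{equation}

Finally we combine \eqref{EQ:ebound} and \eqref{EQ:dbound}. Since $2k\le m$
and $\lambda+2\le3q$, we get
\[
E(F)+m\le\frac\lambda q\bigl(\lambda m+(2k+2)m+8kq\bigr)
\le\Bigl(\frac{\lambda^2}q+\frac{6k}{\sqrt q}+\frac{16k\sqrt q}m\Bigr)m.
\]
As $m\ge g^{1-1/k}/2$, this proves Proposition~\ref{P:global}.\qed

\section{Eliminating a variable}
\label{S:elimination}

We can pass from $k$ variables to $k-1$ by taking a leading coefficient or
by taking a resultant. In this section we estimate the effect of each
operation on the excess. Both estimates come from a lemma about
polynomials in one variable.

Let $K$ be a field containing $\kappa$, with a real-valued valuation $v$
that is trivial on $\kappa$. For $\xi\in\{0,1\}$ and $w\ge0$, define a
valuation on $K[u]$ by
\[
v_{\xi,w}\Bigl(\sum c_i(u-\xi)^i\Bigr)=\min_i\bigl(v(c_i)+iw\bigr).
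\]
We write $\Res_n$ for the resultant of two polynomials that are both
regarded as having degree $n$.

\begin{lemma}
\label{L:roots}
Let $f$ and $h$ be nonzero elements of $K[u]$ of degree at most $n$.
Suppose that $v_{0,\lambda+1}$ is at least $A_0$ on both of them, and that
$v_{1,1}$ is at least $A_1$ on both of them. Set $B=A_0+(\lambda+1)A_1$.
\begin{enumerate}
\item Every coefficient $c$ of $f$ satisfies
$(\lambda+2)v(c)\ge B-(\lambda+1)n$.
\item We have $(\lambda+2)v(\Res_n(f,h))\ge2nB-(\lambda+1)n^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $v$ to an algebraic closure of $K$, and write $f=c_f\prod(u-\alpha)$.
The smallest valuation of a coefficient of $f$ is
$\mu=v(c_f)+\sum_\alpha\min(0,v(\alpha))$. For $x\ge0$, let $r_\xi(x)$ be the
number of roots $\alpha$, counted with multiplicity, such that
$v(\alpha-\xi)>x$. Then
\begin{equation}
\label{EQ:jensen}
v_{\xi,w}(f)=v(c_f)+\sum_\alpha\min\bigl(w,v(\alpha-\xi)\bigr)
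=\mu+\int_0^wr_\xi(x)\,dx.
\end{equation}
No root is counted by both $r_0$ and $r_1$, so $r_0(0)+r_1(0)\le n$. From
\eqref{EQ:jensen} we get $A_0\le\mu+(\lambda+1)r_0(0)$ and
$A_1\le\mu+r_1(0)$. Hence $B\le(\lambda+2)\mu+(\lambda+1)n$, which is~(1).

For (2) we may assume that the resultant is nonzero. Replace $f$ and $h$
with $f+\gamma h$ and $f+\gamma'h$, for distinct $\gamma,\gamma'\in\kappa$.
This preserves the hypotheses, and it multiplies the resultant by
$(\gamma'-\gamma)^n$. For all but finitely many $\gamma$, every coefficient of
$f+\gamma h$, in powers of $u$ or of $u-1$, has valuation equal to the
smaller of the corresponding valuations for $f$ and $h$. So we may assume
that $f$ and $h$ both have degree $n$ and have the same valuations
$v_{\xi,w}$. By \eqref{EQ:jensen} they then have the same $\mu$, $r_0$, and
$r_1$.

Let $\alpha$ and $\beta$ run over the roots of $f$ and $h$. Then
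\[
v(\Res_n(f,h))=2n\mu+\sum_{\alpha,\beta}
\Bigl(v(\alpha-\beta)-\min(0,v(\alpha))-\min(0,v(\beta))\Bigr).
\]
Every term of the sum is nonnegative. If $v(\alpha-\xi)$ and $v(\beta-\xi)$
are both positive, the term is at least the smaller of the two. It follows
that
\[
v(\Res_n(f,h))\ge2n\mu+\int_0^{\lambda+1}r_0(x)^2\,dx+\int_0^1r_1(x)^2\,dx.
\]
Set $i_0=n/(\lambda+2)$ and $i_1=n-i_0$. Using the inequality
$r_\xi^2\ge2i_\xi r_\xi-i_\xi^2$ and \eqref{EQ:jensen}, we see that the right
side is at least
\[
2i_0A_0+2i_1A_1-(\lambda+1)i_0^2-i_1^2
=\frac{2nB-(\lambda+1)n^2}{\lambda+2}.\qedhere
\]
\end{proof}

We will apply the lemma with $k\ge3$, with $K=\kappa(t_1,\dots,t_{k-1})$, and
with $v=-e$. To a form $F$ in $k$ variables we associate the polynomial
\[
f(u)=F(t_1,\dots,t_{k-1},t_1u)\in K[u].
\]
Since $v(t_1)=-1$, and since $t_k=t_1u$ and $t_k-t_1=t_1(u-1)$, the
definitions give
\begin{equation}
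\label{EQ:dictionary}
v_{0,\lambda+1}(f)=-d_k(F)\qquad\text{and}\qquad v_{1,1}(f)=-e(F).
\end{equation}
The remaining degrees are simpler to handle. If $a<k$, we can choose $b<k$
with $b\ne a$. Then $d_a(F)$ is the largest value of $d_a$ on the
coefficients of $F$, viewed as a polynomial in $t_k-t_b$.

\begin{lemma}
\label{L:leading}
Let $F$ be a form in $k\ge2$ variables.
\begin{enumerate}
\item If $k=2$, then $E(F)\ge\deg F$.
\item If $k\ge3$ and $R\in\kappa[t_1,\dots,t_{k-1}]$ is the leading
coefficient of $F$ as a polynomial in $t_k$, then $E(R)\le E(F)$.
\item We have $E(F)\ge0$, and $E(F)\ge d_a(F)$ for every $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
When $k=2$ the form $F$ is a product of linear forms. The excess of $t_1$
and of $t_2$ is $2$, the excess of $t_1-t_2$ is $1$, and the excess of a
linear form that is not proportional to one of these is $\lambda+3$. Since
$d_a\le1$ on linear forms, we obtain (1), and also (3) for $k=2$.

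Suppose $k\ge3$, and let $n$ be the degree of $F$ in $t_k$. We have
$\deg R=\deg F-n$, and $d_a(R)\le d_a(F)$ for $a<k$. The leading coefficient
of $f$ is $t_1^nR$, so Lemma~\ref{L:roots}(1) and \eqref{EQ:dictionary} give
\[
(\lambda+2)e(R)\le(\lambda+1)e(F)+d_k(F)-n.
\]
Because $e(F)\ge0$, adding these inequalities gives (2). If we leave out the
inequality for $d_a$ we get $E(R)-d_a(R)\le E(F)-d_a(F)$ instead. Now (3)
follows by induction and symmetry.
\end{proof}

Leading coefficients alone cannot give a positive lower bound for
$E(F)/\deg F$, because $R$ may be constant. Resultants do not have this
defect.

\begin{lemma}
\label{L:resultant}
Let $k\ge3$ and $0<\theta\le1$, and suppose that $E(R)\ge\theta\deg R$ for
all forms $R$ in $k-1$ variables. Let $F$ be an irreducible form in $k$
variables, of degree $m$, whose degree $n$ in $t_k$ is positive. Let $G$ be
a form that is not divisible by $F$, that has degree at least $m-1$, and
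that has degree at most $n$ in $t_k$. Suppose that $e(G)\le e(F)$, and that
$d_a(G)\le d_a(F)+c_a$ for all $a$, where $c_a\ge0$. Then
\[
E(F)\ge\theta m/2-(c_1+\dots+c_k)-1.
\]
\end{lemma}

\begin{proof}
Let $R=\Res_n(F,G)$, taken with respect to $t_k$. Then $R$ is nonzero, and
it is homogeneous of degree
\[
n(m+\deg G-n)\ge n(2m-1-n)\ge n(m-1).
\]
The resultant is unchanged by a translation of the variable, and it is
homogeneous of degree $n$ in the coefficients of each of its arguments.
Therefore $d_a(R)\le2n(d_a(F)+c_a)$ for $a<k$. The polynomials in $u$
associated to $F$ and $G$ have resultant $t_1^{n^2}R$, so
Lemma~\ref{L:roots}(2) and \eqref{EQ:dictionary} give
\[
(\lambda+2)e(R)\le2n\bigl((\lambda+1)e(F)+d_k(F)+c_k\bigr)-n^2.
\]
Write $c=c_1+\dots+c_k$. Adding our estimates, we find that
\begin{align*}
\theta n(m-1)\le E(R)&\le2n\bigl(E(F)+m+c\bigr)-n^2-n(2m-1-n)\\
&=n\bigl(2E(F)+2c+1\bigr).
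\end{align*}
The lemma follows upon dividing by $2n$.
\end{proof}

\section{Lower bounds on the excess}
\label{S:excess}

Lemma~\ref{L:resultant} says that an extra variable costs us only a factor
of $2$, provided that we can find a form $G$ that closely resembles $F$. We
have two candidates for $G$. An ordinary partial derivative works when
$\deg F$ is much larger than $\lambda$. A derivative along a group of
M\"obius transformations works unless $F$ is highly inseparable in that
direction. The next lemma records what we learn from trying both.

\begin{lemma}
\label{L:structure}
Let $k\ge3$ and $0<\theta\le1$, and suppose that $E(R)\ge\theta\deg R$ for
all forms $R$ in $k-1$ variables. Let $F$ be an irreducible form in $k$
variables, of degree $m$, with $E(F)<\theta m/2$. Let $n_a$ be the degree of
$F$ in $t_a$, and set
\[
J=e(F)+n_1+\dots+n_k-2m.
\]
\begin{enumerate}
\item For every $a$ we have $0\le d_a(F)\le E(F)$ and
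$0\le m-n_a\le E(F)/\theta$.
\item We have $e(F)\ge1$ and $\lambda+2<3m/2$.
\item We have $0<J\le km$, and there is a power $Q\ge1$ of $p$ that divides
$J$ and satisfies
\[
E(F)\ge\theta m/2-\min(\lambda,kQ)-1.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since $E(t_a)=k$, the form $F$ is not a multiple of $t_a$, and so
$d_a(F)\ge0$. Lemma~\ref{L:leading} gives $d_a(F)\le E(F)$ and
$\theta(m-n_a)\le E(F)$. This proves (1), and shows that $n_a>m/2$ for
every~$a$.

If $e(F)$ were $0$, then $F$ would be a polynomial in the differences of the
variables, and we would have $d_a(F)=n_a>m/2>E(F)$. Thus $e(F)\ge1$, and
$\lambda+2\le m+E(F)<3m/2$. This proves (2). In particular $m>2$.

Next we turn to (3). Since $F$ is irreducible it is not a $p$-th power, so
$G=\partial F/\partial t_a$ is nonzero for some $a$. To compute $e$, or $d_c$
with $c\ne a$, we may choose the index $b$ to be different from $a$; then
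$\partial/\partial t_a$ is differentiation with respect to a coordinate of
weight $0$. Therefore $e(G)\le e(F)$ and $d_c(G)\le d_c(F)$ for $c\ne a$,
while $d_a(G)\le d_a(F)+\lambda$. Lemma~\ref{L:resultant} gives
\[
E(F)\ge\theta m/2-\lambda-1.
\]

To construct the second derivative, we use the coordinates $y_1=-t_1$ and
$y_c=t_c-t_1$ for $c\ge2$, and we write $F=H(y_1,\dots,y_k)$. Let $\nu_c$ be
the degree of $H$ in $y_c$, so that $\nu_1=e(F)$ and $\nu_c=n_c$ for $c\ge2$.
The reciprocal polynomial
\[
H^*(x_1,\dots,x_k)=x_1^{\nu_1}\cdots x_k^{\nu_k}\,H(1/x_1,\dots,1/x_k)
\]
is a form of degree $\sum\nu_c-m$. Because $H$ is irreducible and is not
linear, $H^*$ is irreducible and has degree $\nu_c$ in $x_c$.

The multiplicity of $H^*$ at $(1,\dots,1)$ equals that of $H$ at
$(1,\dots,1)$. This is the multiplicity of $F$ at $(-1,0,\dots,0)$, which is
$m-n_1$. So if we write $H^*=\sum b_ix_1^i$, where the $b_i$ are polynomials
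in the differences $x_c-x_1$, then the largest exponent $i$ that occurs is
\[
\deg H^*-(m-n_1)=J.
\]
In particular $0\le J\le km$. If $k\ge4$ then $J>0$, because each $n_a$
exceeds $m/2$. If $k=3$ and $J=0$, then $H^*$ is an irreducible binary form in
$x_2-x_1$ and $x_3-x_1$, so it is linear. But then $m=\sum\nu_c-1\le2$, which
we have excluded. Thus $J>0$ in every case.

Let $Q$ be the largest power of $p$ that divides all of the exponents $i$
with $b_i\ne0$; in particular, $Q$ divides $J$. The coefficient of $\tau^Q$ in
$H^*(x_1+\tau,\dots,x_k+\tau)$ is $\sum(i/Q)b_ix_1^{i-Q}$, which is nonzero.
Substituting $x_c=1/y_c$ and clearing denominators, we find that the
coefficient $G$ of $\tau^Q$ in
\begin{equation}
\label{EQ:flow}
\prod_c(1+\tau y_c)^{\nu_c}\cdot
H\Bigl(\frac{y_1}{1+\tau y_1},\dots,\frac{y_k}{1+\tau y_k}\Bigr)
\end{equation}
is nonzero. This $G$ is a form of degree $m+Q$ whose degree in each $y_c$ is
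at most $\nu_c$. It follows that $e(G)\le e(F)$ and that $G$ has degree at most
$n_k$ in $t_k$. It also follows that $F$ does not divide $G$, for the quotient
would have positive degree without involving any $y_c$.

The substitution $y_c\mapsto y_c/(1+\tau y_c)$ sends $y_c-y_b$ to
\[
\frac{y_c-y_b}{(1+\tau y_c)(1+\tau y_b)}.
\]
Each of the linear forms $t_c$ and $t_c-t_b$ is, up to sign, one of the $y$'s
or a difference of two of them, so the substitution multiplies it by a power
series in $\tau y_1,\dots,\tau y_k$. Now write $F$ as a sum of monomials in the
coordinates that define $d_a$. We see from \eqref{EQ:flow} that $G$ is a sum of
the same monomials, each multiplied by a homogeneous polynomial of degree
$Q$. Hence $d_a(G)\le d_a(F)+Q$ for every $a$, and Lemma~\ref{L:resultant}
gives $E(F)\ge\theta m/2-kQ-1$.
\end{proof}

We prove both parts of Proposition~\ref{P:local} by induction on $k$. The
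case $k=2$ is Lemma~\ref{L:leading}(1), so let $k\ge3$. The excess and the
degree are additive, so we may assume that $F$ is irreducible, of degree~$m$.

\subsection{Proof of Proposition~\ref{P:local}(1)}
Let $\theta=2^{3-k}-6(k-1)/\sqrt p$. It is enough to show that
\[
E(F)\ge(\theta/2-3k/\sqrt p)\,m.
\]
Since $E(F)\ge0$, we may assume that $\theta>0$ and that $E(F)<\theta m/2$.
Then Lemma~\ref{L:structure} applies, and it gives
$\sqrt p\le\lambda\le3m/2$.

Because $q$ is an odd power of $p$, either $Q\le\sqrt{q/p}$ or
$Q\ge\sqrt{pq}$. In the first case $kQ\le k\lambda/\sqrt p\le2km/\sqrt p$. In
the second case $\lambda\le2Q/\sqrt p\le2km/\sqrt p$, since $Q\le J\le km$. We
also have $1\le km/\sqrt p$. The inequality we want now follows from
Lemma~\ref{L:structure}(3).

\subsection{Proof of Proposition~\ref{P:local}(2)}
When $p$ is small, $Q$ and $\lambda$ may both be comparable to $m$, and then
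neither derivative is good enough. We will show that in this situation $F$
provides an impossibly good rational approximation to $\sqrt q/Q$.

Write $\theta=\delta_{k-1}$, $\delta=\delta_k$, $\ell=\lambda+2$, and $e=e(F)$.
The hypotheses for $k$ imply those for $k-1$, so the induction hypothesis
holds with this $\theta$. Suppose that $E(F)<\delta m$. Since
$\delta\le\theta/4$, Lemma~\ref{L:structure}(3) gives
$\min(\lambda,kQ)+1\ge\theta m/4$. As $\sqrt q\ge\ell/2$, it follows that
\begin{equation}
\label{EQ:comparable}
\min(\sqrt q,Q)\ge\frac{\theta m}{8k}.
\end{equation}

We have $\ell e-m=E(F)-\sum d_a(F)$, so Lemma~\ref{L:structure}(1) shows that
$|\ell e-m|\le k\delta m$. In particular $\ell e\le2m$, and our hypotheses on
$\lambda$ give
\[
e\le\delta m\qquad\text{and}\qquad|e\sqrt q-m|\le(k+2)\delta m.
\]
We also have $J-(k-2)m=e-\sum(m-n_a)$, so the same lemma shows that
\[
|J-(k-2)m|\le(k+1)\delta m/\theta.
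\]
Set $U=(k-2)e\sqrt q$. Then $0<U\le2km$, and the last two displays give
\begin{equation}
\label{EQ:close}
|U-J|\le2k^2\delta m/\theta.
\end{equation}

On the other hand, the integer $U^2-J^2$ is nonzero, because $q$ is not a
square. It is divisible by the smaller of $q$ and $Q^2$, because both are
powers of $p$. From \eqref{EQ:comparable} we conclude that
\[
|U-J|\ge\frac{\min(q,Q^2)}{U+J}\ge\frac{\theta^2m}{192k^3}.
\]
Comparing this with \eqref{EQ:close} gives $\delta\ge\theta^3/(384k^5)$,
contrary to the definition of $\delta_k$. Proposition~\ref{P:local} is
proved.\qed

\begin{remark}
The exceptional case in this argument does occur when $q$ is a square. Let
$Q\ge3$ be a power of $p$, and let $h_j$ be the sum of all monomials of degree
$j$ in $t_1,t_2,t_3$. The form $F=h_{Q-1}$ is the second divided difference of
$t^{Q+1}$, so translating all three variables by $T$ turns $F$ into
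$F+Th_{Q-2}$. Thus $e(F)=1$. Also $F=t_3h_{Q-2}+(t_1-t_2)^{Q-1}$. If
$\lambda=Q-2$, then $d_a(F)=0$ for each $a$, and so $E(F)=1$ while
$\deg F=Q-1$.
\end{remark}

\section{Limits imposed by explicit examples}
\label{S:examples}

We close with three families of curves, all well known, that limit the ways
in which Theorem~\ref{T:main} could be strengthened.

First, if $g\le q^{1/2-\varepsilon}$, then Weil's lower bound shows that every
genus-$g$ curve over $\FF_q$ has $(1+o(1))q$ points, which is far more than
$2g\sqrt q$. So the exponent $1+\varepsilon$ in the theorem cannot be replaced
with any number less than $1$.

Second, the theorem fails for square $q$. Let $q=r^2$, and consider the
Hermitian curve $y^r+y=x^{r+1}$. Its quotient by a subgroup of index $p^i$ in
the group of translations of $y$ has genus $g=r(p^i-1)/2$, and it has
$p^iq+1=q+1+2g\sqrt q$ rational points; see~\cite{GSX}. For fixed $p$ and
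$r\to\infty$, the ratio $\log g/\log q$ can be made to approach any number
between $1/2$ and $1$.

Third, we must have $\delta\le2-\sqrt2$, even if we consider only genera below
$q$ and take $\varepsilon<1/2$. Let $q=2r^2$ with $r$ a power of $2$, and
consider the Suzuki curve $y^q+y=x^r(x^q+x)$ studied in~\cite{HS}. It is an
elementary abelian cover of the $x$-line in which every finite rational point
splits completely, and each of its quadratic subcovers has genus $r$. A
subcover of degree $2^i$ therefore has genus $g=r(2^i-1)$ and has $2^iq+1$
rational points, and this number is greater than $\sqrt2\,g\sqrt q$.

\end{document}
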